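\documentclass{amsart}
\usepackage{amsmath,amssymb,longtable,hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\bC{\mathbb C}
\newcommand\bQ{\mathbb Q}
\newcommand\bZ{\mathbb Z}
\newcommand\bP{\mathbb P}
\newcommand\bG{\mathbb G}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cO{\mathcal O}
\newcommand\cT{\mathcal T}
\newcommand\wt{\operatorname{wt}}
\newcommand\lct{\operatorname{lct}}
\newcommand\vol{\operatorname{vol}}
\newcommand\ord{\operatorname{ord}}
\newcommand\mult{\operatorname{mult}}
\newcommand\dv{\operatorname{div}}
\newcommand\Supp{\operatorname{Supp}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Proj{\operatorname{Proj}}
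\newcommand\Sym{\operatorname{Sym}}
\newcommand\Cl{\operatorname{Cl}}

\title[Exact gaps of log canonical thresholds]
{Exact gaps of log canonical thresholds\\ for hyperstandard coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
  We find the largest log canonical threshold below $1$, and the
  smallest log discrepancy of a klt Calabi-Yau pair, in every dimension
  and for hyperstandard coefficients of any sufficiently large
  denominator $q$. Both are given by the Sylvester sequence started at
  $q$, as Koll\'ar conjectured for $q=2$. For arbitrary $q$ we obtain
  polynomial bounds, with optimal exponents, in the ACC theorems for
  thresholds and in the lower bound for volumes of log canonical pairs.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix an integer $q\ge2$ and define two sequences by $u_0=q$,
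$s_i=u_{i-1}+1$, $u_i=u_{i-1}s_i$. For $q=2$ the numbers
$q,s_1,s_2,\dotsc$ are Sylvester's $2,3,7,43,\dotsc$. In general they
give the greedy expansion
\begin{equation}\label{eq:greedy}
  \frac1q=\frac1{s_1}+\dotsb+\frac1{s_n}+\frac1{u_n}.
\end{equation}
The \emph{hyperstandard set} of denominator $q$ is
\[
  \Phi_q=\Big\{1-\frac{j}{qm}\ \Big|\ j,m\in\bZ,\ 0\le j\le q,\ m\ge1\Big\}.
\]
It consists of the coefficients that arise by adjunction from
coefficients in $\frac1q\bZ$. The set $\Phi_2=\{1-\frac1m\}\cup\{1\}$ is
the set of standard coefficients.

Take general hyperplanes $L_0,\dotsc,L_{n+1}$ in $\bP^n$. By
\eqref{eq:greedy},
\begin{equation}\label{eq:example}
  \Big(\bP^n,\ \frac1qL_0+\sum_{i=1}^n\Big(1-\frac1{s_i}\Big)L_i
  +\Big(1-\frac1{u_n}\Big)L_{n+1}\Big)
\end{equation}
is a klt Calabi-Yau pair with coefficients in $\Phi_q$. Its last
coefficient is very close to~$1$.

The ACC theorems of Hacon-McKernan-Xu \cite{HMX} show that, for fixed
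$n$ and $q$, such a coefficient cannot approach $1$ from below, and
neither can a log canonical threshold. They do not give the size of
these gaps. For standard coefficients, Koll\'ar proved that
\eqref{eq:example} is extremal when $n\le2$ \cite{Kol94}, and the same
is conjectured in all dimensions, see \cite[8.16]{Kol97} and \cite{ETW}.

For other coefficient sets, the work so far concerns surfaces.
Liu-Shokurov \cite{LS} found the gap $\frac1{13}$ for surfaces without
boundary. He-Shokurov \cite{HS} gave a formula for the local gap and a
computer-assisted algorithm for the global one. Liu
\cite[Remark~6.2]{Liu} points out the difficulty of writing the gap as
an explicit function of the denominator, already in dimension two. We
find this function in every dimension, for all but finitely many $q$.

\begin{maintheorem}\label{main:cy}
  For each $n\ge1$ there is $q_0(n)$ such that the following holds for
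  $q\ge q_0(n)$. Let $X$ be a normal projective variety of dimension
  $n$, and let $B$ be a boundary with coefficients in $\Phi_q$.
  \begin{enumerate}
  \item Suppose that $D\ne0$ is an effective $\bZ$-divisor, $0\le t<1$,
    the pair $(X,B+tD)$ is log canonical, and $K_X+B+tD\equiv0$. Then
    $t\le1-1/u_n$.
  \item Suppose that $(X,B)$ is log canonical and $K_X+B\equiv0$. Then
    every nonzero log discrepancy of $(X,B)$ is at least $1/u_n$.
  \end{enumerate}
  Both bounds are attained by \eqref{eq:example}.
\end{maintheorem}

The local statement also controls the gaps below other rational numbers.

\begin{maintheorem}\label{main:lct}
  Let $n\ge2$ and $q\ge q_0(n)$. Let $(X,B)$ be a log canonical pair of
  dimension $n$ with coefficients in $\Phi_q$. Let $t=\lct(X,B;D)$ for
  an effective $\bQ$-Cartier $\bZ$-divisor $D\ne0$.
  \begin{enumerate}
  \item If $t<1$ then $t\le1-1/u_{n-1}$. This bound is attained.
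  \item If $t<p/q$ for an integer $1\le p\le q$, then $t\le p/q-p/u_n$.
    For $p=1$ this bound is attained by the hypersurface
    $x_1^{s_1}+\dotsb+x_n^{s_n}=0$ in $\bC^n$.
  \end{enumerate}
\end{maintheorem}

Taking $B=0$ in (2) gives a statement about a fixed set, that of all
$n$-dimensional log canonical thresholds. For all but finitely many $q$,
its largest element below $\frac1q$ is
$\frac1{s_1}+\dotsb+\frac1{s_n}$.

Let $\beta_n$ be the smallest volume of an $n$-dimensional log canonical
pair of general type with standard coefficients. It is positive by
\cite{HMX}.

\begin{maintheorem}\label{main:vol}
  Let $q\ge q_0(n)$. The smallest volume $V_n(q)$ of an $n$-dimensional
  projective log canonical pair of general type with coefficients in
  $\Phi_q$ satisfies
  \[
    \beta_n\,u_{n+1}^{-n}\ \le\ V_n(q)\ \le\ u_{n+1}^{-n}.
  \]
\end{maintheorem}

For arbitrary $q$ we get the correct order of magnitude.

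\begin{maintheorem}\label{main:all}
  There is $c_n>0$ such that, for every $q\ge2$, the inequalities of
  Theorems~\ref{main:cy} and~\ref{main:lct} hold with each $1/u_i$
  replaced by $c_nq^{-2^i}$, and $V_n(q)\ge c_nq^{-n2^{n+1}}$. None of
  these exponents can be improved.
\end{maintheorem}

The number $q_0(n)$ can be computed from $\beta_1,\dotsc,\beta_n$, but
we give no numerical value for it. In particular, we do not prove
Koll\'ar's original conjecture, which is the case $q=2$.

\medskip

The proof takes place on an affine cone over the Calabi-Yau pair. The
Harder-Narasimhan slopes of its tangent sheaf play the role of the
fractions $1/s_i$. We first show that, up to a constant, they satisfy
the product-sum inequalities known for lattice simplices \cite{AKN}.
(For the sequence $u_i$ in toric geometry, see Ambro \cite{Amb}.) For a
nearly extremal pair this forces the slopes to be distinct, and the cone
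is then birationally a tower of affine lines. We go down this tower and
keep track of denominators. A step that departs from the greedy one
costs a factor close to $2$, and for large $q$ the later steps cannot
recover it.

Section~\ref{sec:prelim} reduces the problem to klt pairs of Picard
number one. Section~\ref{sec:cone} constructs the cone and states the
inequality behind all four theorems. The product inequality is proved in
Section~\ref{sec:leaves}, and one step of the descent is carried out in
Section~\ref{sec:elim}. Section~\ref{sec:proofs} finishes the proofs. We
work over~$\bC$.

\subsection*{Table of notations}

\renewcommand{\arraystretch}{1.2}
\begin{longtable}{ll}
  $u_i,\ s_i$ & $u_0=q$, $s_i=u_{i-1}+1$, $u_i=u_{i-1}s_i$\\
  $\beta_n$ & smallest volume for standard coefficients, with $\beta_0=1$\\
  $\cT_n(q)$ & Calabi-Yau thresholds in dimension $\le n$\\
  $v(\Omega)$ & logarithmic order of a top form $\Omega$\\
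  $\wt$ & weight of a homogeneous element\\
  $K_\cF$ & field of rational first integrals of a foliation $\cF$\\
  $w_i$ & Harder-Narasimhan slopes, with multiplicities\\
  $b$ & $(p\wt f+\wt g)/q$
\end{longtable}

\section{Preliminaries}\label{sec:prelim}

\subsection{Sylvester numbers}

Induction on $n$ gives \eqref{eq:greedy}, as well as
\begin{equation}\label{eq:size}
  s_1\dotsb s_n=u_n/q,\qquad q^{2^n}\le u_n<(q+1)^{2^n}.
\end{equation}
The denominator of a rational number is always taken in lowest terms.
The exact constants in our theorems come from the following lemma.

\begin{lemma}\label{lem:greedy}
  Fix $k\ge0$ and $C>0$, and let $q$ be sufficiently large. Given
  rational numbers $\alpha_1,\dotsc,\alpha_k\in(1,1+C/q]$, put $N_0=q$
  and $N_i=N_{i-1}\lfloor\alpha_iN_{i-1}\rfloor$. If each $\alpha_i$ has
  denominator $\le N_{i-1}$, then
  \[
    \prod_{i=1}^k\Big(1-\frac1{\alpha_i}\Big)\ge\frac q{u_k}.
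  \]
\end{lemma}
\begin{proof}
  We have $\alpha_i\ge1+1/N_{i-1}$, so the $i$-th factor is at least
  $1/(N_{i-1}+1)$. If $\lfloor\alpha_iN_{i-1}\rfloor=N_{i-1}+1$ for all
  $i$, then $N_i=u_i$ and we conclude by \eqref{eq:size}.

  Otherwise $\alpha_i\ge1+2/N_{i-1}$ for some $i$, and that factor is at
  least $2/(N_{i-1}+2)$. For every $j$ we have
  $N_j\le(1+C/q)^{2^j-1}q^{2^j}$. So the product is at least
  $(2-O(1/q))\,q^{1-2^k}$, which exceeds $q/u_k$ for large $q$.
\end{proof}

\subsection{Pairs, forms and valuations}

We follow \cite{Kol13} for singularities of pairs and adjunction, and we
abbreviate log canonical to lc. We use the following result.

\begin{theorem}[{\cite[Theorem 1.3]{HMX}}]\label{thm:hmx}
  Fix $n$ and a DCC set $I\subset[0,1]$. The volumes $\vol(K_X+B)$ of
  $n$-dimensional projective lc pairs with coefficients in $I$ satisfy
  the DCC. In particular, there is a smallest positive one.
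\end{theorem}

By a \emph{valuation} of a function field $K/\bC$ we mean a divisorial
one: $v=\lambda\ord_P$, where $\lambda\in\bQ_{>0}$ and $P$ is a prime
divisor on a normal model. For a nonzero rational top form $\Omega$, put
\[
  v(\Omega)=\lambda(\ord_P\Omega+1).
\]
This number is unchanged when $v$ is extended to a finite extension
of~$K$. Suppose that $v$ is trivial on a subfield $K'$ and that
$\Omega=\Omega''\wedge\Omega'$ with $\Omega'$ a top form of $K'$. Then
$v(\Omega)$ is computed by the same formula from $\Omega''$ on the
geometric generic fiber.

\subsection{Reduction to Picard number one}

\begin{definition}\label{def:type}
  Let $0<t<1$. A pair $(Y,\Gamma)$ has \emph{type $(q,t)$} if
  \[
    \Gamma=\Delta+\frac1qG+tD,
  \]
  where $D\ne0$ and, for some integers $m_P\ge1$ and $j_P,l_P\ge0$,
  \[
    \Delta=\sum\Big(1-\frac1{m_P}\Big)P,\qquad
    G=\sum\frac{j_P}{m_P}P,\qquad D=\sum\frac{l_P}{m_P}P.
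  \]
  Let $\cT_n(q)$ be the set of those $t$ for which there is a projective
  lc pair of type $(q,t)$ and dimension $\le n$ with
  $K_Y+\Gamma\equiv0$.
\end{definition}

Such a $t$ is rational. If $B$ has coefficients in $\Phi_q$ and $D\ne0$
is an effective $\bZ$-divisor, then $B+tD$ has type $(q,t)$.

The type is preserved by adjunction. Indeed, a coefficient of the
different is $1$ or $(e-1+\sum b_i)/e$. Here $e\ge1$ is an integer, the
$b_i$ are coefficients of $\Gamma$, possibly repeated, and
$\sum b_i\le1$. If two of the summands have $m_P>1$, then both equal
$\frac12$, no summand involves $t$, and the coefficient is $1$.
Otherwise the coefficient has the form $(m-1+j/q+lt)/m$, with $l>0$ as
soon as some summand involves~$t$.

The next lemma is a standard reduction, cf.\ \cite{MP} and
\cite[\S11]{HMX}.

\begin{lemma}\label{lem:reduction}
  \textup{(1)} Suppose that an lc pair of type $(q,t)$ and dimension
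  $n\ge2$ has an lc center contained in $\Supp D$. Then
  $t\in\cT_{n-1}(q)$.

  \textup{(2)} Every $t\in\cT_n(q)$ is realized by a klt pair
  $(Y,\Gamma)$ such that $1\le\dim Y\le n$ and $Y$ is $\bQ$-factorial of
  Picard number one.
\end{lemma}
\begin{proof}
  Suppose that a component of $D$ has coefficient $1$ in $\Gamma$. Then
  $j/q+lt=1$ with $l>0$. Take $\bP^1$ with $l$ points of coefficient
  $t$, one point of coefficient $j/q$, and two points of coefficient
  $\frac12$. This pair proves both parts, so from now on we exclude this
  case.

  Part (1) is \cite[Lemma~5.1]{HMX}. That lemma produces a projective lc
  Calabi-Yau pair of dimension $\le n-1$ whose coefficients arise by
  adjunction from those of $\Gamma$. One of them involves the
  coefficient of a chosen component through the lc center.

  For (2), take an example of the smallest dimension and pass to a
  $\bQ$-factorial dlt modification. If $Y$ is a curve, replace each
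  point of coefficient $1$ by two general points of coefficient
  $\frac12$.

  Now let $\dim Y\ge2$, and run an MMP for $K_Y+\Gamma-tD\equiv-tD$. By
  \cite{BCHM} it ends with a Mori fiber space. Its steps are crepant for
  $(Y,\Gamma)$, and $D$ is positive on each of its extremal rays. The
  base is a point, since otherwise a general fiber would be a smaller
  example.

  It remains to show that $\lfloor\Gamma\rfloor=0$. A component $T$ of
  $\lfloor\Gamma\rfloor$ is either contracted by a $D$-positive ray, or
  survives to the last model, where $D$ is ample. In both cases $T$
  meets $D$ on some model. Adjunction to the normalization of $T$ then
  gives a smaller example, a contradiction.
\end{proof}

\section{The cone over a Calabi-Yau pair}\label{sec:cone}

\subsection{Cones and slopes}

A \emph{cone} is a normal affine variety $X=\Spec R$ of dimension
$\ge2$, where $R$ is graded by nonnegative rational weights and has only
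constants in weight zero. We may rescale all weights by a positive
rational number. Write $R_{\le m}$ for the span of the homogeneous
elements of weight $\le m$.

A graded $R$-module defines a sheaf on the polarized orbifold
$[(X\setminus0)/\bG_m]$, and so has a degree. We scale the degree so
that a free module with one generator of weight $-w$ has degree $w$. The
usual slope theory applies, as one sees by pulling back to a finite
cover by a normal projective variety. Thus torsion-free graded modules
have Harder-Narasimhan (HN) filtrations, and reflexive tensor and
symmetric products of semistable modules are semistable. We list the HN
slopes $w_1\ge w_2\ge\dotsb$ with multiplicities, so that their sum is
the degree. For example, the slopes of the tangent sheaf of a weighted
affine space are the weights of its coordinates.

A \emph{foliation} is a saturated graded submodule $\cF\subset T_X$
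closed under the Lie bracket. Its field of rational first integrals
$K_\cF$ is algebraically closed in $\bC(X)$.

\subsection{The main inequality}

\begin{definition}\label{def:datum}
  An \emph{admissible datum} consists of a cone $X$ whose canonical
  module is generated by a homogeneous form $\omega$, a foliation $\cG$,
  integers $1\le p\le q$, and nonzero homogeneous elements $f,g\in R$,
  not both constant. We put
  \[
    b=\frac{p\wt f+\wt g}q,\qquad
    \psi(v)=\frac pq\min\{0,v(f)\}+\frac1q\min\{0,v(g)\},
  \]
  and we require the following.
  \begin{enumerate}
  \item[(a)] Every term of the HN filtration of $\cG$ has free
    determinant.
  \item[(b)] $v(\omega)>\psi(v)$ for every valuation $v$ of $\bC(X)$
    that is trivial on $K_\cG$.
  \end{enumerate}
\end{definition}

\begin{theorem}\label{thm:key}
  Fix $k\ge1$ and let $q$ be sufficiently large in terms of $k$. Every
  admissible datum with $\cG$ of rank $k$ satisfies the following.
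  \begin{enumerate}
  \item $b-\deg\cG\ge qb/u_k$.
  \item If $p=q$ and $\wt g\le\wt f$, then $b-\deg\cG\ge\wt f/u_{k-1}$.
  \end{enumerate}
\end{theorem}

The proof occupies Sections~\ref{sec:leaves}, \ref{sec:elim}
and~\ref{sec:keyproof}. We first show how the theorem applies to pairs.

\subsection{From pairs to cones}

\begin{theorem}\label{thm:T}
  Let $q$ be sufficiently large in terms of $n$, and let $t\in\cT_n(q)$.
  Then $t\le1-1/u_n$. Moreover, if $t<p/q$ with $1\le p\le q$, then
  $t\le p/q-p/u_{n+1}$.
\end{theorem}
\begin{proof}[Proof, assuming Theorem~\ref{thm:key}]
  Take $(Y,\Gamma)$ as in Lemma~\ref{lem:reduction}(2). The sequence
  $u_i$ increases, so we may assume that $\dim Y=n$.

  Let $Q=\sum P/m_P$, the sum being over the components of $\Gamma$.
  This divisor is ample. Put
  \[
    X'=\Spec\bigoplus_{i\ge0}H^0(Y,\lfloor iQ\rfloor)z^i.
  \]
  We use the standard description of divisors on $X'$ \cite{Wat}. The
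  projection $\pi\colon X'\setminus0\to Y$ has multiplicity $m_P$ over
  $P$. One has $\dv z=\pi^*Q$, and
  $\dv(\eta\wedge d\log z)=\pi^*(\dv\eta+\Delta)$ for a rational top
  form $\eta$ on $Y$.

  The pair $(Y,\Delta)$ is klt log Fano, so $\Cl Y$ is finitely
  generated, and its rank is one. Hence $\Cl X'$ is finite. Let
  $X\to X'$ be the abelian cover, \'etale in codimension one, associated
  with this group. Then $X$ is a cone, and every divisor pulled back
  from $X'$ is principal.

  Choose a homogeneous generator $\omega$ of the canonical module of
  $X$. Choose homogeneous equations $f$ and $g$ of the pullbacks of $D$
  and $G$. Then $\wt f>0$. The foliations $T_X$ and $\ker df$ are Galois
  invariant, and so are their HN filtrations. These filtrations descend
  to $X'$, so both foliations satisfy (a).

  For sufficiently divisible $e$, let $\eta$ be a rational $e$-canonical
  form on $Y$ with divisor $-e\Gamma$. Comparing divisors on $X$ gives,
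  up to a constant,
  \[
    \omega^e=g^{e/q}f^{et}\,\eta\,(d\log z)^e.
  \]
  Taking weights, we find
  \begin{equation}\label{eq:degT}
    \deg T_X=\wt\omega=\tfrac1q\wt g+t\wt f.
  \end{equation}
  The same identity shows that $v(\omega)-\frac1qv(g)-tv(f)$ is the log
  discrepancy of the restriction of $v$ for the plt pair
  $(Y\times\bP^1,\ \Gamma\times\bP^1+Y\times\{0,\infty\})$. Therefore
  \begin{equation}\label{eq:plt}
    v(\omega)\ge\tfrac1qv(g)+tv(f).
  \end{equation}
  Equality holds only for valuations over $Y\times0$ or $Y\times\infty$,
  and these have $v(f)\ne0$.

  Let $t<p/q$. The right side of \eqref{eq:plt} is at least $\psi(v)$,
  and it is strictly greater if $v(f)\ne0$. So $\cG=T_X$ gives an
  admissible datum of rank $n+1$. By \eqref{eq:degT} and
  Theorem~\ref{thm:key}(1),
  \[
    (p/q-t)\wt f=b-\deg T_X\ge p\wt f/u_{n+1}.
  \]
  This is the second assertion.

  For the first assertion take $p=q$. If $\wt g\le\wt f$, then
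  Theorem~\ref{thm:key}(2) gives $(1-t)\wt f\ge\wt f/u_n$.

  If $\wt g>\wt f$, take $\cG=\ker df$, of rank $n$, and use the
  functions $(1,g)$ in place of $(f,g)$. A valuation trivial on $K_\cG$
  has $v(f)=0$, so \eqref{eq:plt} is strict for it and (b) holds. The
  map $df$ embeds $T_X/\cG$ in a free module of rank one and degree
  $\wt f$. Thus $\deg\cG\ge\deg T_X-\wt f$, and Theorem~\ref{thm:key}(1)
  gives
  \[
    (1-t)\wt f\ge\tfrac1q\wt g-\deg\cG\ge\wt g/u_n>\wt f/u_n.\qedhere
  \]
\end{proof}

\section{Leaves of positive foliations}\label{sec:leaves}

Fix an admissible datum. In this section $\cF$ is a term of the HN
filtration of $\cG$ whose slopes $w_1\ge\dotsb\ge w_k$ are all positive.
It is a foliation. Indeed, the bracket $\bigwedge^2\cF\to\cG/\cF$
vanishes, because the source has slopes $\ge2w_k$ and the target has
slopes $<w_k$.

Let $X^\circ$ be the open set where $X$ is smooth and $\cF$ is a
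subbundle. Its complement has codimension $\ge2$. Let
$\overline X=X\cup\Proj R$ be the projective cone. Let $H$ be the ample
$\bQ$-divisor at infinity, scaled so that a homogeneous $h\in R$ has
polar divisor $(\wt h)H$.

\subsection{The degree of a leaf}

The next proof combines the algebraicity argument of Bost and
Bogomolov-McQuillan \cite{Bos,BM} with the jet estimates of Lyu-Zhang
\cite{LZ} and Bie-Yu \cite[\S3]{BY}.

\begin{lemma}\label{lem:jets}
  The foliation $\cF$ is algebraically integrable. The closure of its
  generic leaf has $H$-degree at most $3/(w_1\dotsb w_k)$.
\end{lemma}
\begin{proof}
  The graded module $\cE=R_{\le m}\otimes_\bC R$ is a direct sum of rank
  one modules of degree $\ge-m$. Over $X^\circ$, a section of $\cE$ is a
  family of functions indexed by the points $x\in X^\circ$. Let $\cE_j$
  consist of the families that vanish to order $\ge j$ at $x$ along the
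  leaf through $x$. There are graded inclusions
  \[
    \cE_j/\cE_{j+1}\subset\Sym^j\cF^*,
  \]
  and the $\cE_j$ stabilize at a submodule $\cE_\infty$. The rank
  $\ell=\ell(m)$ of $\cE/\cE_\infty$ is the dimension of the restriction
  of $R_{\le m}$ to the leaf through the generic point.

  The slopes of $\Sym^j\cF^*$ are the numbers $-w\cdot I$ with
  $I\in\bZ_{\ge0}^k$ and $|I|=j$. Hence there is a set
  $J\subset\bZ_{\ge0}^k$ of $\ell$ elements such that
  \[
    -m\ell\le\deg(\cE/\cE_\infty)\le-\sum_{I\in J}w\cdot I.
  \]
  Among subsets of the positive orthant of volume $\ell$, the mean of
  $w\cdot y$ is smallest for a simplex $\{w\cdot y\le\text{const}\}$.
  Applying this to the union of the cubes $I+[0,1]^k$, we get
  \[
    \frac k{k+1}\,(k!\,\ell\,w_1\dotsb w_k)^{1/k}\le m+\frac12\sum w_i.
  \]
  Thus $\ell(m)=O(m^k)$. The Zariski closure of the leaf therefore has
  dimension $k$, which means that $\cF$ is algebraically integrable. The
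  degree of this closure is $\lim k!\,\ell(m)/m^k$, and
  $(1+1/k)^k<3$.
\end{proof}

\subsection{The volume form of a leaf}

Let $\kappa$ be an algebraic closure of $K_\cF$. Let $W$ be the
normalization of the closure of the geometric generic leaf in
$\overline X_\kappa$. We keep the letter $H$ for the pullback of $H$ to
$W$.

By (a), $\det\cF$ is generated by a $k$-vector field $\Pi$ of weight
$-\deg\cF$. The contraction $\theta_\cF=\iota_\Pi\omega$ is a
homogeneous form that is regular and nowhere zero on $X^\circ$. Let
$\omega_W$ be the rational top form on $W$ dual to $\Pi$.

\begin{lemma}\label{lem:form}
  \begin{enumerate}
  \item $\theta_\cF$ is a top form of the field $K_\cF$. Consequently,
    $v(\omega)=v(\omega_W)$ for every divisorial valuation $v$ of
    $\kappa(W)/\kappa$.
  \item If a prime divisor $P\subset W$ is not in $\Supp H$, then
    $\ord_P\omega_W=0$.
  \item If $P\subset\Supp H$, then
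    $\ord_P\omega_W+1\le-\deg\cF\cdot\mult_PH$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  (1) For a vector field $\xi$ in $\cF$, the Lie derivative
  $L_\xi\theta_\cF$ is a regular multiple of $\theta_\cF$ on $X^\circ$.
  The rule $\xi\mapsto L_\xi\theta_\cF/\theta_\cF$ is a graded
  homomorphism $\cF\to R$. It is zero, since the slopes of $\cF$ are
  positive. Write $\theta_\cF=h\,dy_1\wedge dy_2\wedge\dotsb$ for a
  transcendence basis $(y_i)$ of $K_\cF$. It follows that $h\in K_\cF$.
  Finally, $\omega=\pm\omega_W\wedge\theta_\cF$.

  (2) We argue as in \cite[\S4]{ADK}. Choose $h_2,\dotsc,h_k\in R$ whose
  residues form a transcendence basis of $\kappa(P)/\kappa$. Choose a
  regular function $h_1$ on $W\setminus H$ that is a uniformizer at $P$.
  On $W$ we have
  \begin{equation}\label{eq:jac}
    dh_1\wedge\dotsb\wedge dh_k=\Pi(dh_1,\dotsc,dh_k)\,\omega_W,
  \end{equation}
  and the left side has order zero at $P$. The derivation
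  $\Pi(d(\cdot),dh_2,\dotsc,dh_k)$ preserves the coordinate ring of the
  closure of the leaf in $X_\kappa$. By Seidenberg's theorem \cite{Sei},
  it preserves the normalization of this ring. So
  $\ord_P\omega_W\le0$. Since $f$ and $g$ are regular at $P$, condition
  (b) gives the opposite inequality.

  (3) The image of $P$ in $\Proj R_\kappa$ has dimension $k-1$. Choose
  $h_1,\dotsc,h_k\in R$ of the same weight $e>0$ that do not vanish on
  this image, and whose ratios $h_i/h_1$, $i\ge2$, are algebraically
  independent on it. Put $v=\ord_P$ and $\mu=\mult_PH$. Then
  $v(h_i)=-e\mu$, and $\bigwedge d\log h_i$ has a simple pole along $P$.
  So the left side of \eqref{eq:jac} has logarithmic order $-ke\mu$.

  The function $\Pi(dh_1,\dotsc,dh_k)$ lies in $R$ and has weight
  $ke-\deg\cF$. Its order is therefore at least $-(ke-\deg\cF)\mu$, and
  (3) follows.
\end{proof}

\subsection{The product inequality}

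\begin{proposition}\label{prop:product}
  Assume that $\wt f\le1$ and $\wt g\le1$, and put $r=b-\deg\cF$. Then
  $r>0$, and
  \[
    r\ge\min\Big\{\frac b4,\ \frac{k\beta_{k-1}}{6(2k+3)^k}\cdot
    \frac{w_1\dotsb w_k}q\Big\}.
  \]
\end{proposition}
\begin{proof}
  Take a resolution $Z\to W$ on which $f$ and $g$ define morphisms to
  $\bP^1$. We arrange that the preimage of $\Supp H$ and the exceptional
  divisors form a reduced simple normal crossing divisor $E$.

  For a prime divisor $P\subset Z$ with valuation $v$, put
  $a(P)=v(\omega)-\psi(v)$. By (b) and Lemma~\ref{lem:form},
  \begin{equation}\label{eq:a}
    a(P)\in\tfrac1q\bZ_{>0},\qquad
    \sum_{P\subset E}a(P)P
    =\dv\omega_W+E+\tfrac pq(f)_\infty+\tfrac1q(g)_\infty.
  \end{equation}
  We will find a divisor with $a(P)=O(rH^k)$.

  \smallskip\emph{Step 1: a pencil.}
  Put $c_f=p/q$ and $c_g=1/q$. Let $P$ be a component of $H$ on $W$, of
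  multiplicity $\mu$. By Lemma~\ref{lem:form}(3),
  \[
    0<a(P)\le r\mu-\sum_{h=f,g}c_h\big(\mu\wt h-\mult_P(h)_\infty\big).
  \]
  Both terms of the sum are nonnegative. Hence $r>0$ and $a(P)\le r\mu$.

  Assume from now on that $r\le b/4$. Choose $h\in\{f,g\}$ with
  $c_h\wt h\ge b/2\ge2r$. The same inequality gives
  $\mult_P(h)_\infty\ge\frac12\mu\wt h$. So $h\colon Z\to\bP^1$ is
  nonconstant, and its fiber $T=(h)_\infty$ satisfies
  \begin{equation}\label{eq:gamma}
    \gamma:=\min_{P\subset T}\frac{a(P)}{\mult_PT}\le\frac{2r}{\wt h}.
  \end{equation}

  \smallskip\emph{Step 2: the minimum is attained on a log canonical
    model.}
  Let $M$ be half the sum of two general fibers of $f$ and two general
  fibers of $g$. A constant function contributes nothing to $M$. Put
  \[
    \Theta=E-\tfrac1{2q}(E-T_{\rm red})+M.
  \]
  The pair $(Z,\Theta)$ is log smooth and has standard coefficients. By
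  \eqref{eq:a},
  \[
    K_Z+\Theta\sim_\bQ\sum_{P\subset T}a(P)P
    +\sum_{P\subset E,\ P\not\subset T}\big(a(P)-\tfrac1{2q}\big)P+M_1,
  \]
  where $M_1$ is a nonnegative combination of general fibers of $f$ and
  $g$. The right side is effective and its support contains $E$, so it
  is big. Write it as $\Xi+\gamma T$. Then $\Xi\ge0$, and a component of
  $T$ attains the minimum in \eqref{eq:gamma} exactly when it does not
  occur in $\Xi$.

  For small $\varepsilon>0$ the pair $(Z,\Theta-\varepsilon T)$ is klt,
  and $T$ is pulled back from $\bP^1$. By \cite{BCHM}, $(Z,\Theta)$
  therefore has a log canonical model $(Z',\Theta')$ over $\bP^1$. Let
  $T'$ and $\Xi'$ be the pushforwards of $T$ and $\Xi$. The divisor
  $\Xi'$ is $\bQ$-Cartier. On a common resolution, the pullback of $\Xi$
  is at least the pullback of $\Xi'$.

  Take a component of $T$ that does not occur in $\Xi$. Its center on
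  $Z'$ lies in $T'$ but not in $\Supp\Xi'$. A component $P'$ of $T'$
  containing this center does not occur in $\Xi'$. Writing
  $\mu'=\mult_{P'}T'$, we obtain
  \begin{equation}\label{eq:attained}
    1/q\le a(P')=\gamma\mu'.
  \end{equation}

  \smallskip\emph{Step 3: bounding $\mu'$.}
  By the cone theorem \cite[Theorem~1.1]{Fuj}, each
  $(K_{Z'}+\Theta')$-negative extremal ray contains a curve on which
  $K_{Z'}+\Theta'$ has degree $\ge-2k$. Such a curve dominates $\bP^1$.
  Hence $A=K_{Z'}+\Theta'+2kT'$ is nef.

  Adjunction to the normalization of $P'$ gives an lc pair with standard
  coefficients and ample log canonical class. So
  $A^{k-1}\cdot P'\ge\beta_{k-1}$. With $\lambda=1/\wt h$ we get
  \[
    k\lambda\mu'\beta_{k-1}\le k\lambda A^{k-1}\cdot T'
    \le(A+\lambda T')^k=\vol\big(K_Z+\Theta+(2k+\lambda)T\big).
  \]
  To estimate this volume, push forward to $W$. There
  $\dv\omega_W+H_{\rm red}\le0$ by Lemma~\ref{lem:form}. Also
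  $(f)_\infty\le H$, $(g)_\infty\le H$ and $(h)_\infty\le(\wt h)H$. So
  the volume is at most $(2k+3)^kH^k$. Together with \eqref{eq:gamma}
  and \eqref{eq:attained}, this gives
  \[
    \frac1q\le2r\lambda\mu'\le\frac{2(2k+3)^k}{k\beta_{k-1}}\,rH^k.
  \]
  Now apply Lemma~\ref{lem:jets}.
\end{proof}

\section{Eliminating one variable}\label{sec:elim}

In this section we push a function such as $\psi$ down along a fibration
in affine lines. Thresholds over a valued field have been expressed
through valuations of coefficients by Alexeev \cite{Ale}, for
Weierstrass fibrations of Sylvester type, and by Jiao \cite{Jia} and
Bie-Du-Yu \cite[\S\S3--4]{BDY}, for linear projections. We use the
invariants of binary forms, and we also keep track of denominators.

\subsection{The statement}

Let $S\subset R$ be a graded subalgebra with fraction field $K$. Let
$\partial\ne0$ be a derivation of $S$ of weight $-w<0$. It is locally
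nilpotent. Put $S'=\ker\partial$, with fraction field $K'$. As for any
locally nilpotent derivation, there is $x\in K$ such that
\[
  S\subset K'[x],\qquad K=K'(x),\qquad\partial=d/dx.
\]
Fix a subfield $\bC\subset\kappa_0\subset K'$. In this section all
valuations are trivial on $\kappa_0$. Fix also a top form $\Omega'$ of
$K'$, and put $\Omega=dx\wedge\Omega'$.

\begin{definition}
  A function $\psi$ on the valuations of $K$ has \emph{size $(r,N)$ over
    $S$} if:
  \begin{enumerate}
  \item $\psi(v)=\frac1m\min_{h\in U}v(h)$ for some integer $m\ge1$ and
    some nonzero finite-dimensional subspace $U\subset S_{\le rm}$;
  \item $\psi(v)$ has denominator $\le N$ whenever $v$ takes values in
    $\bZ$.
  \end{enumerate}
\end{definition}

The function in Definition~\ref{def:datum} has size $(b,q)$ over $R$.
Indeed, take $m=q$ and $U=\langle1,f^p,g,f^pg\rangle$.

\begin{proposition}\label{prop:elim}
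  Suppose that $\psi$ has size $(r,N)$ over $S$ with $r<2w$, and that
  $v(\Omega)>\psi(v)$ for all $v$. Put
  $\alpha=\frac1m\max_{h\in U}\deg_xh$.
  \begin{enumerate}
  \item One has $1<\alpha\le r/w$, and $\alpha$ has denominator $\le N$.
  \item Suppose that $K'$ is transcendental over $\kappa_0$. Then there
    is a function $\psi'$ of size $(r-w,\ N\lfloor\alpha N\rfloor)$ over
    $S'$ such that $\nu(\Omega')>\psi'(\nu)$ for all valuations $\nu$
    of~$K'$.
  \item Suppose moreover that
    $\psi(v)=\min\{0,v(f)\}+\frac1q\min\{0,v(g)\}$, where $f,g\in S$
    have degree $\le1$ in $x$. Then $\psi'$ has size $(r-w,q)$.
  \end{enumerate}
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:elim}}

The valuation $v=-\deg_x$ has $v(\Omega)=-1$ and $\psi(v)=-\alpha$. So
$\alpha>1$, and its denominator is at most $N$. Some $h\in U$ has
$\partial^{\alpha m}h\ne0$. Weights are nonnegative, so
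$\alpha mw\le rm$. This proves (1). In particular, $\alpha<2$.

\smallskip\emph{Step 1: optimal discs.}
Let $\nu$ be a valuation of $K'$, and extend it to an algebraic closure
$\overline{K'}$. For $\zeta\in\overline{K'}$ and $\rho\in\bQ$, the disc
$\{\nu(x-\zeta)\ge\rho\}$ defines a valuation of $K$ by
\[
  v_{\zeta,\rho}\Big(\sum a_j(x-\zeta)^j\Big)=\min_j\,(\nu(a_j)+j\rho).
\]
It satisfies $v_{\zeta,\rho}(\Omega)=\rho+\nu(\Omega')$. Define
\begin{equation}\label{eq:push}
  \psi'(\nu)=\max_{\zeta,\rho}\,\big(\psi(v_{\zeta,\rho})-\rho\big).
\end{equation}

Let us check that the maximum exists. For fixed $\zeta$, the function
$\rho\mapsto\psi(v_{\zeta,\rho})$ is concave and piecewise linear, with
rational breakpoints. Its slopes decrease from $\alpha>1$ to
$\psi(\ord_\zeta)$, and $0\le\psi(\ord_\zeta)<1$ by the hypothesis. So
there is a maximum for each $\zeta$. Now fix a basis of $U$. A disc that
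contains no root of a basis element can be enlarged, without changing
$\psi$, until it contains one. Thus finitely many centers suffice.

Call a disc \emph{optimal} if it attains the maximum. The hypothesis,
applied to an optimal disc, gives $\nu(\Omega')>\psi'(\nu)$.

\smallskip\emph{Step 2: invariants.}
Since $\alpha<2$, we may view each $h\in U$ as a binary form of degree
$2m$ over $K'$. Recall that some homogeneous $\mathrm{SL}_2$-invariant
of positive degree is nonzero on a form of degree $2m$ exactly when all
roots of the form, including $\infty$, have multiplicity $\le m$. Choose
$e$ such that the invariants of degree $e$ suffice for this test.

An invariant $I$ of degree $e$ is unchanged by translations of $x$, and
it is isobaric of weight $em$ in the coefficients. By translation
invariance, $I(h)$ can be evaluated on the Taylor coefficients
$\partial^jh/j!\in S$. Therefore
\[
  I(h)\in S'_{\le em(r-w)}.
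\]
Let $U'$ be the span of all these elements, for all $I$ and all
$h\in U$.

Given a disc, choose $\tau,\lambda\in\overline{K'}$ with
$\nu(\tau)=\rho$ and $\nu(\lambda)=m\psi(v_{\zeta,\rho})$. For $h\in U$,
the polynomial $h(\zeta+\tau y)/\lambda$ has integral coefficients. Let
$\tilde h(y)$ be its reduction. The value of $I$ on this polynomial is
$\tau^{em}\lambda^{-e}I(h)$. Hence
\begin{equation}\label{eq:inv}
  \nu(I(h))\ge em\big(\psi(v_{\zeta,\rho})-\rho\big),
\end{equation}
with equality if $I(\tilde h)\ne0$.

Suppose that the disc is optimal. Comparison with slightly larger discs
shows that some $\tilde h$ has degree $\ge m$. Comparison with slightly
smaller discs shows that, at each point of the affine line, some
$\tilde h$ vanishes to order $\le m$. By Bertini's theorem, for general
$h\in U$ the polynomial $\tilde h$ has degree $\ge m$ and all its roots
have multiplicity $\le m$. So equality holds in \eqref{eq:inv} for
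some~$I$. We conclude that
\[
  \psi'(\nu)=\frac1{em}\min_{h'\in U'}\nu(h').
\]

\smallskip\emph{Step 3: a rational center.}
By Step 2, an optimal disc contains at least $m$ roots of a general
$h\in U$. Such an $h$ has fewer than $2m$ roots, so any two optimal
discs meet.

Let $K'^{\,h}\subset\overline{K'}$ be the henselization of $K'$. Its
absolute Galois group permutes the optimal discs and preserves their
radii. Two discs of equal radius that meet coincide, so this group
preserves each optimal disc. The residue characteristic is zero, so the
average of the conjugates of a center is again a center. We may
therefore take $\zeta\in K'^{\,h}$.

\smallskip\emph{Step 4: denominators.}
Suppose that $\nu$ is $\bZ$-valued on $K'$, and hence on $K'^{\,h}$. On
an interval of linearity, write
\[
  \psi(v_{\zeta,\rho})=\frac{a+l\rho}{d},\qquad
  a,l,d\in\bZ,\quad d>0,\quad\gcd(a,l,d)=1.
\]
Choose integers $i$ and $j>0$ such that $i/j$ lies in this interval and
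$aj+li\equiv1\pmod d$. The valuation $jv_{\zeta,i/j}$ is $\bZ$-valued on
$K$, and $\psi$ takes the value $(aj+li)/d$ on it. Hence $d\le N$.

Let $\rho_0$ be the smallest optimal value of $\rho$ for the center
$\zeta$. Let $(a,l,d)$ and $(a',l',d')$ describe the pieces to the left
and to the right of $\rho_0$. Then $0\le l'/d'\le1<l/d\le\alpha$, and
\[
  d\,\psi'(\nu)=a+(l-d)\rho_0,\qquad d'\psi'(\nu)=a'+(l'-d')\rho_0.
\]
Eliminating $\rho_0$ gives $(ld'-l'd)\,\psi'(\nu)\in\bZ$. Since
$0<ld'-l'd\le\lfloor\alpha N\rfloor N$, this proves~(2).

In case (3), $\psi(v_{\zeta,\rho})$ is a sum of two functions of the
form $\min\{0,i,j+\rho\}$ with $i,j\in\bZ\cup\{\infty\}$, taken with
coefficients $1$ and $\frac1q$. Its breakpoints are integers. Thus
$\rho_0\in\bZ$ and $\psi'(\nu)\in\frac1q\bZ$. \qed

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:key}}\label{sec:keyproof}

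If $\cG$ has no positive slope, then $\deg\cG\le0$ and both claims are
clear. Otherwise, replace $\cG$ by the largest term of its HN filtration
that has only positive slopes. The datum stays admissible, the degree
does not decrease, and the rank does not increase. So we may assume that
$w_1\ge\dotsb\ge w_k>0$.

Rescale the weights so that $qb=1$ in case (1), and $\wt f=1$ in
case~(2). In both cases $\wt f\le1$ and $\wt g\le1$. In case (2) we have
$1\le b\le2$. Put
\[
  r_i=b-w_1-\dotsb-w_i,\qquad
  \sigma_0=b,\qquad\sigma_i=\sigma_0\dotsb\sigma_{i-1}/q.
\]
For $i\ge1$ one has $\sigma_i=(b/q)^{2^{i-1}}$ and
$\sigma_i/\sigma_{i-1}\le2/q$.

Suppose that the theorem fails. Then $r_k<1/u_k$ in case (1), and
$r_k<1/u_{k-1}$ in case (2). By \eqref{eq:size}, in both cases
\begin{equation}\label{eq:fail}
  r_k<\sigma_k.
\end{equation}
Below, the constants implied by $\gtrsim$, $\asymp$ and $O$ depend only
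on $k$.

\smallskip\emph{Step 1: the slopes are widely separated.}
Proposition~\ref{prop:product} gives $r_k>0$, so all $w_i<b\le2$. We
claim that
\begin{equation}\label{eq:ps}
  r_i\gtrsim w_1\dotsb w_i/q\qquad(1\le i\le k).
\end{equation}
The right side is $\lesssim w_i<b$. If $i=k$ or $w_i>w_{i+1}$, the claim
follows from Proposition~\ref{prop:product}. If $w_i=w_{i+1}$, it
follows from $r_i>w_{i+1}$.

We show by induction on $i<k$ that $r_i\gtrsim\sigma_i$ and
$w_{i+1}\asymp r_i$. The first statement is clear for $i=0$. For $i>0$
it follows from \eqref{eq:ps} and the previous cases. Together with
\eqref{eq:fail}, it gives $r_k\le r_i/2$ for large $q$. Then
\[
  r_i/2\le r_i-r_k=w_{i+1}+\dotsb+w_k\le kw_{i+1}\le kr_i,
\]
which is the second statement.

Now \eqref{eq:fail} and \eqref{eq:ps} give
$r_0\dotsb r_{k-1}\lesssim\sigma_0\dotsb\sigma_{k-1}$. Hence
$r_i\asymp\sigma_i$ and $w_i\asymp\sigma_{i-1}$ for all $i$. For large
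$q$ it follows that
\begin{equation}\label{eq:sep}
  w_1>\dotsb>w_k,\qquad r_{i-1}/w_i=1+r_i/w_i=1+O(1/q).
\end{equation}

\smallskip\emph{Step 2: a tower of affine lines.}
By \eqref{eq:sep}, the HN filtration is a full flag of foliations
$0=\cF_0\subset\dotsb\subset\cF_k=\cG$. Put $K_i=K_{\cF_i}$,
$S_i=R\cap K_i$ and $\theta_i=\theta_{\cF_i}$, with $\theta_0=\omega$.
By Lemma~\ref{lem:form}(1), $\theta_i$ is a top form of $K_i$. Define a
derivation $\partial_i$ of $K_{i-1}$ by
\[
  dh\wedge\theta_i=\partial_i(h)\,\theta_{i-1}.
\]
It has kernel $K_i$ and weight $-w_i$. The forms $\theta_i$ and
$\theta_{i-1}$ are regular and nowhere zero in codimension one on $X$.
Therefore $\partial_i$ preserves $S_{i-1}$, and it is locally nilpotent
there.

By induction on $i$, the fraction field of $S_i$ is $K_i$. Moreover,
$\theta_{i-1}=dx_i\wedge\theta_i$ for an element $x_i$ with
$\partial_ix_i=1$. Each step of the tower is thus in the setting of
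Section~\ref{sec:elim}, with $\kappa_0=K_k$. By \eqref{eq:sep} we have
$r_{i-1}<2w_i$.

\smallskip\emph{Step 3: case \textup{(1)}.}
Start from $\psi_0=\psi$, of size $(r_0,q)$, and apply
Proposition~\ref{prop:elim} repeatedly. We obtain numbers
$\alpha_1,\dotsc,\alpha_k$ and, for $i<k$, functions $\psi_i$ of size
$(r_i,N_i)$ over $S_i$. Here $N_0=q$ and
$N_i=N_{i-1}\lfloor\alpha_iN_{i-1}\rfloor$.

Each $\alpha_i$ has denominator $\le N_{i-1}$ and satisfies
$1<\alpha_i\le r_{i-1}/w_i$. The last inequality says that
$r_i\ge r_{i-1}(1-1/\alpha_i)$. By \eqref{eq:sep},
Lemma~\ref{lem:greedy} applies, and
\[
  r_k\ge r_0\prod_{i=1}^k(1-1/\alpha_i)\ge\frac1q\cdot\frac q{u_k}
  =\frac1{u_k}.
\]
This is a contradiction.

\smallskip\emph{Step 4: case \textup{(2)}.}
Here $w_1=b-r_1>\frac12$, so $f$ and $g$ have degree $\le1$ in $x_1$.
Since $\alpha_1=\deg_{x_1}f+\frac1q\deg_{x_1}g>1$, both have degree
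exactly one. In particular, $w_1\le\wt g\le1$, and
\[
  r_1=1+\tfrac1q\wt g-w_1\ge\tfrac1q.
\]
If $k=1$, this is already a contradiction. If $k>1$, then $\psi_1$ has
size $(r_1,q)$ by Proposition~\ref{prop:elim}(3). The argument of
Step~3, applied to the remaining $k-1$ variables, gives
\[
  r_k\ge r_1\cdot\frac q{u_{k-1}}\ge\frac1{u_{k-1}},
\]
again a contradiction. \qed

\subsection{Proofs of Theorems~\ref{main:cy}--\ref{main:all}}

Choose $q_0(n)$ so that Theorem~\ref{thm:T} holds for $q\ge q_0(n)$ in
all dimensions $\le n$.

\begin{proof}[Proof of Theorem~\ref{main:cy}]
  In (1), either $t=0$ or $t\in\cT_n(q)$, and Theorem~\ref{thm:T}
  applies.

  For (2), let $P$ be a divisor over $X$ with log discrepancy $0<a<1$.
  Pass to a dlt modification, and extract $P$ if it is not yet a divisor
  there \cite[Corollary~1.4.3]{BCHM}. The crepant boundary has the form
  $B'+(1-a)P$, where $B'$ has coefficients in $\Phi_q$. Now apply (1).
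\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:lct}]
  We may assume that $0<t<1$. The pair $(X,B+tD)$ has type $(q,t)$ and
  has an lc center in $\Supp D$. By Lemma~\ref{lem:reduction}(1),
  $t\in\cT_{n-1}(q)$. Both inequalities now follow from
  Theorem~\ref{thm:T}.

  The affine cone over the $(n-1)$-dimensional pair \eqref{eq:example},
  with $D$ the last hyperplane, attains the bound in (1). The threshold
  of $\sum x_i^{s_i}$ is $\sum1/s_i$, which equals $1/q-1/u_n$ by
  \eqref{eq:greedy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:vol}]
  On $\bP^n$, take $B=\frac1qL_0+\sum_{i=1}^{n+1}(1-\frac1{s_i})L_i$.
  Then $K_{\bP^n}+B$ has degree $1/u_{n+1}$. This gives the upper bound.

  For the lower bound, we may assume that $(X,B)$ is log smooth, by
  passing to a log resolution and adding the reduced exceptional
  divisor. Write $B=\Delta+\frac1qD$ as follows. A component of
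  coefficient $1$ goes into $\Delta$. A component of coefficient
  $1-\frac j{qm}<1$ gets the coefficient $1-\frac1m$ in $\Delta$ and
  $\frac{q-j}m$ in $D$. Put $\varepsilon=1/u_{n+1}$ and
  $t_0=1/q-\varepsilon$.

  We claim that $K_X+\Delta+t_0D$ is pseudo-effective. Otherwise, its
  MMP ends with a Mori fiber space $X'\to Z$. Since $K_{X'}+B'$ is big,
  there is $t\in(t_0,1/q)$ with $K_{X'}+\Delta'+tD'\equiv0$ over $Z$. If
  $(X',\Delta'+tD')$ is lc, a general fiber shows that $t\in\cT_n(q)$,
  contrary to Theorem~\ref{thm:T}. If it is not lc, then $n\ge2$ and
  $t'=\lct(X',\Delta';D')$ lies in $[t_0,t)$. By
  Lemma~\ref{lem:reduction}(1) and Theorem~\ref{thm:T}, we get
  $t'\le1/q-1/u_n<t_0$. This contradiction proves the claim.

  Let $\Delta^+$ be obtained from $\Delta$ by raising its coefficients
  along $\Supp D$ to $1$. It has standard coefficients, and
  $B\le\Delta^+\le\Delta+D$. So $K_X+\Delta^+$ is big, and
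  \[
    K_X+B\ge(1-\varepsilon)(K_X+\Delta+t_0D)+\varepsilon(K_X+\Delta^+).
  \]
  Therefore
  $\vol(K_X+B)\ge\varepsilon^n\vol(K_X+\Delta^+)\ge\varepsilon^n\beta_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:all}]
  Put $q'=q\,q_0(n)$. Then $\Phi_q\subset\Phi_{q'}$. Apply
  Theorems~\ref{main:cy}--\ref{main:vol} with $q'$ in place of $q$, and
  use the upper bound in \eqref{eq:size}. The examples above exist for
  every $q$, so the lower bound in \eqref{eq:size} shows that the
  exponents are optimal.
\end{proof}

\end{document}
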